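\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\id}{\mathrm{id}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\supp}{\operatorname{supp}}

\title{On groups, a series test determines which heat kernel decay yields the Liouville property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\gamma$ be a non-decreasing function. We prove that the bound $\mu^{(2n)}(\id)\ge e^{-\gamma(n)}$ forces the Liouville property for random walks on countable groups if and only if $\sum_k\exp(-C\gamma(2^k)^2/2^k)$ diverges for every $C>0$. Neither symmetry nor finite entropy is assumed. In particular, $-\log\mu^{(2n)}(\id)=o(\sqrt{n\log\log n})$ is sufficient, and $o$ cannot be replaced by $O$, even for simple random walks on solvable groups. This improves a theorem of Peres and Zheng and answers their question on the decay $\exp(-n^{1/2})$. For finitely supported measures we also obtain optimal entropy bounds; at the decay $\exp(-n^{1/2})$ the optimal bound is $n/\log\log n$.
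\end{abstract}

\section{Introduction}

Throughout, $G$ is a countable group and $\mu$ is a probability measure whose support generates $G$ as a group. The $\mu$-random walk is $W_n=X_1\cdots X_n$, where the $X_i$ are independent with law $\mu$. We write $\mu^{(n)}$ for the law of $W_n$ and $H_\mu(n)$ for its Shannon entropy. We say that $(G,\mu)$ has the \emph{Liouville property} if it carries no non-constant bounded harmonic function. When $H_\mu(1)<\infty$, this is equivalent to $H_\mu(n)=o(n)$, by the entropy criterion of Avez, Derriennic and Kaimanovich--Vershik \cite{Avez,Der,KV}. We measure the decay of the heat kernel by the non-decreasing function
\[
\gamma_\mu(n)=-\log\max_{g\in G}\mu^{(n)}(g).
\]
Note that $\gamma_\mu(n)\le\gamma_\mu(2n)\le-\log\mu^{(2n)}(\id)$. The second inequality is an equality if $\mu$ is symmetric.

Peres and Zheng \cite[Theorem 1.1]{PZ} proved that a symmetric measure of finite entropy has the Liouville property if $\mu^{(2n)}(\id)\ge e^{-\gamma(n)}$ for a regular function $\gamma(n)=o(n^{1/2})$. They asked whether $\gamma(n)=O(n^{1/2})$ is enough. In this article we determine exactly which functions $\gamma$ are enough.

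\begin{theorem}\label{main}
Let $\gamma:[1,\infty)\to(0,\infty)$ be non-decreasing, and consider the series
\begin{equation}\label{series}
\sum_{k=0}^\infty\exp\left(-C\,\frac{\gamma(2^k)^2}{2^k}\right).
\end{equation}
\begin{enumerate}
\item[(i)] Suppose that \eqref{series} diverges for every $C>0$. Then every pair $(G,\mu)$ with $\gamma_\mu(n)\le\gamma(n)$ for all large $n$ has the Liouville property. This applies in particular if $\mu^{(2n)}(\id)\ge e^{-\gamma(n)}$ for all large $n$.
\item[(ii)] Suppose that \eqref{series} converges for some $C>0$. Then there are a solvable group $G$ of derived length at most $3$ and a measure $\mu$, uniform on a finite symmetric generating set, such that $\mu^{(2n)}(\id)\ge e^{-\gamma(n)}$ for all large $n$ and $(G,\mu)$ does not have the Liouville property.
\end{enumerate}
\end{theorem}

In part (i) the measure may be non-symmetric and may have infinite entropy. The test places the threshold at an iterated logarithm.

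\begin{corollary}\label{loglog}
The pair $(G,\mu)$ has the Liouville property if
\[
\lim_{n\to\infty}\frac{-\log\mu^{(2n)}(\id)}{\sqrt{n\log\log n}}=0
\qquad\text{or}\qquad
\liminf_{n\to\infty}\frac{-\log\mu^{(2n)}(\id)}{\sqrt n}<\infty .
\]
For every $\epsilon>0$ there is a simple random walk on a finitely generated solvable group which fails the Liouville property and satisfies $\mu^{(2n)}(\id)\ge\exp(-\epsilon\sqrt{n\log\log n})$ for all large $n$.
\end{corollary}

The test does not change when $\gamma$ is multiplied by a constant. Consequently the stability statement \cite[Corollary 1.2]{PZ} extends to the whole range of Theorem \ref{main}(i).

\begin{corollary}\label{stability}
Let $\mu$ be a symmetric finitely supported measure on $G$ with $\mu^{(2n)}(\id)\ge e^{-\gamma(n)}$ for all $n$, where $\gamma$ is as in Theorem \ref{main}(i). Let $\Gamma$ be a finitely generated group quasi-isometric to $G$. Then every symmetric measure on $\Gamma$ with generating support and finite second moment has the Liouville property.
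\end{corollary}

The partial sums of the same series govern the growth of entropy. For $n>0$ put
\begin{equation}\label{defu}
u_\gamma(n)=\inf\Bigg\{u>0:\ \sum_{k\ge0:\ 2^k\le n\gamma(2^k)}\exp\left(-\frac{\gamma(2^k)^2}{u\,2^k}\right)\ge\frac12\Bigg\},
\end{equation}
with $\inf\emptyset=\infty$. The function $u_\gamma$ is positive and non-increasing, and
\begin{equation}\label{scaling}
u_{L\gamma}(n)=L^2u_\gamma(Ln)\qquad\text{for all }L>0.
\end{equation}

\begin{theorem}\label{entropy}
Let $\gamma:[1,\infty)\to(0,\infty)$ be non-decreasing.
\begin{enumerate}
\item[(i)] If $\mu$ is finitely supported and $\max\{\gamma_\mu(n),\log n\}\le\gamma(n)$ for all large $n$, then there is $C=C(\mu,\gamma)$ such that
\[
H_\mu(n)\le Cn\min\{1,u_\gamma(n)\}\qquad\text{for all }n\ge1.
\]
\item[(ii)] Suppose that $\gamma(n)=o(n)$ and that $\gamma(n)/n^\beta$ is non-decreasing for some $\beta>1/3$. Then there are a solvable group of derived length at most $3$, a measure $\mu$ uniform on a finite symmetric generating set, and $c>0$, such that $\mu^{(2n)}(\id)\ge e^{-\gamma(n)}$ for all large $n$ and
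\[
H_\mu(n)\ge cn\min\{1,u_\gamma(n)\}\qquad\text{for all }n\ge1.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Evaluating \eqref{defu} gives the following orders of magnitude for large $n$.
\[
\begin{array}{ll|l}
\gamma(n)&&n\,u_\gamma(n)\\ \hline
n^\beta,&0<\beta<1/2&n^{\beta/(1-\beta)}\\[2pt]
n^{1/2}(\log n)^{-\kappa},&\kappa\ge0&n(\log n)^{-2\kappa}/\log\log n\\[2pt]
n^{1/2}(\log\log n)^{\kappa},&0\le\kappa\le1/2&n(\log\log n)^{2\kappa-1}
\end{array}
\]
The first line is the bound of \cite[Theorem 1.4]{PZ}, which is proved there for all symmetric measures of finite entropy. The other two lines are outside the range of the entropy bounds of \cite{PZ}, and they are optimal by part (ii). For example, when $-\log\mu^{(2n)}(\id)=O(n^{1/2})$ the largest possible entropy of a finitely supported walk has order $n/\log\log n$. This exceeds the order $n/\log n$ on $\Z_2\wr\Z^2$ \cite{Ers}. We make no claim of optimality outside the hypotheses of part (ii).
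\end{remark}

\subsubsection*{Related works}

Gournay \cite{Gou} first linked slow decay of the return probability to the Liouville property, by way of Hilbert compression. Saloff-Coste and Zheng \cite{SZ} treated $\gamma(n)=n^\beta$ with $\beta<1/2$ for symmetric measures of finite second moment. To our knowledge, the theorem of Peres and Zheng was the strongest general criterion of this kind. In the other direction, Kotowski and Vir\'ag \cite{KoV} constructed a non-Liouville group with return probability at least $\exp(-n^{1/2+o(1)})$; see \cite{SZperm} for further estimates on such permutation wreath products.

The proof in \cite{PZ} finds a small set which contains $W_n$ with probability close to one. By Shannon's theorem for random walks, a probability bounded away from zero already suffices. This is used by Matte Bon \cite[Fact A.3]{MB}, and it underlies the cautiousness criterion of Erschler and Frisch \cite{EF}. Together with Lemma \ref{small} below, it is all that is needed for $\gamma(n)=O(n^{1/2})$ and finite entropy. To go further we use probabilities that tend to zero but are not summable over dyadic times, as in the classical proof of the law of the iterated logarithm.

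Our examples are abelian extensions of $\Z\wr\Z$ with lamps in a tower of finite fields. Placing larger finite groups at larger distances along $\Z$ is an idea familiar from the diagonal products of Brieussel and Zheng \cite{BZ}. Bounding entropy from below by conditioning on the base walk is standard for wreath products \cite{Ers}, and is developed for linear groups in \cite{EF}. The additional ingredient here is a random choice of the action, which keeps the lamp increments linearly independent while they lie in a small space.

Section \ref{sec:info} contains two lemmas on the lower tail of $-\log\mu^{(n)}(W_n)$. Parts (i) of the two theorems are proved in Section \ref{sec:upper}, and parts (ii) in Section \ref{sec:sharp}.

\section{The information function}\label{sec:info}

For integers $0\le s\le t$ let
\[
I_{s,t}=-\log\mu^{(t-s)}(W_s^{-1}W_t),\qquad I_n=I_{0,n}.
\]
Then $\EE I_n=H_\mu(n)$ and $0\le I_{r,t}\le I_{r,s}+I_{s,t}$ for $r\le s\le t$. The variable $I_{s,t}$ depends only on $X_{s+1},\dots,X_t$ and has the law of $I_{t-s}$.

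The first lemma shows that a large atom at time $m$ forces $I_n$ to be small, with a definite probability, at each earlier time $n$.

\begin{lemma}\label{small}
Suppose that $\gamma_\mu(m)\le\gamma$, where $\gamma$ is a real number. Then for $1\le n\le m$,
\[
\PP\big(I_n\le\gamma+\log(2m)\big)\ge\exp\left(-\frac{\gamma+1}{\lfloor m/n\rfloor}\right).
\]
\end{lemma}

\begin{proof}
Let $x=\gamma+\log(2m)$, $A=\{g:\mu^{(n)}(g)\ge e^{-x}\}$ and $p=\mu^{(n)}(A)=\PP(I_n\le x)$. Splitting $\mu^{(n)}$ into its restrictions to $A$ and to $G\setminus A$, we get, for any probability measure $\eta$,
\[
\|\mu^{(n)}*\eta\|_\infty\le p\|\eta\|_\infty+e^{-x}.
\]
By induction, $\|\mu^{(rn)}\|_\infty\le p^r+re^{-x}$ for all $r\ge1$. For $r=\lfloor m/n\rfloor$ the left side is at least $e^{-\gamma}$, and $re^{-x}\le e^{-\gamma}/2$. Hence $p^r\ge e^{-\gamma}/2\ge e^{-\gamma-1}$.
\end{proof}

We recall some standard facts on the Poisson boundary; see \cite{KV,Kai}. Let $\vartheta$ be the shift of the sequence $(X_i)$. The boundary is a measurable $G$-space, and the walk determines a random point $\xi$ in it, with $\xi=X_1\cdot(\xi\circ\vartheta)$. Let $\nu$ be the law of $\xi$. Given $X_1,\dots,X_n$, the law of $\xi$ is $W_n\nu$. Thus $\nu=\sum_g\mu^{(n)}(g)\,g\nu$, and so $dg\nu/d\nu\le1/\mu^{(n)}(g)$ whenever $\mu^{(n)}(g)>0$. Set
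\[
\varphi=\log\frac{dX_1\nu}{d\nu}(\xi),\qquad h_\mu=\EE\varphi\in[0,\infty].
\]
The negative part of $\varphi$ is integrable because $\EE e^{-\varphi}\le1$. The number $h_\mu$ is the Furstenberg entropy, that is, the $\mu$-average of the relative entropy of $g\nu$ with respect to $\nu$. If $h_\mu=0$, then $g\nu=\nu$ for all $g\in\supp\mu$, and the Poisson formula shows that $(G,\mu)$ has the Liouville property. If $H_\mu(1)<\infty$, then $h_\mu=\lim H_\mu(n)/n$.

The next lemma strengthens the lower bound in Shannon's theorem. It does not require finite entropy.

\begin{lemma}\label{summable}
If $0<a<h_\mu$, then
\[
\sum_{j=0}^\infty\ \max_{2^j\le n<2^{j+1}}\PP(I_n\le an)<\infty .
\]
\end{lemma}

\begin{proof}
By the chain rule for Radon--Nikodym derivatives, almost surely
\[
\sum_{i=0}^{n-1}\varphi\circ\vartheta^i=\log\frac{dW_n\nu}{d\nu}(\xi)\le I_n .
\]
Choose $L$ so large that the integrable variable $\psi=\min\{\varphi,L\}$ satisfies $\EE\psi>a$. Shifting the last inequality gives $I_{s,t}\ge\sum_{i=s}^{t-1}\psi\circ\vartheta^i$.

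Let $n_j$ attain the $j$-th maximum, and put $t_j=n_0+\dots+n_j$. Then $t_j\le4n_j$. The ergodic theorem, applied at the times $t_{j-1}$ and $t_j$, shows that almost surely
\[
I_{t_{j-1},t_j}\ge n_j\EE\psi-o(n_j).
\]
So only finitely many of the events $\{I_{t_{j-1},t_j}\le an_j\}$ occur. These events are independent, and therefore their probabilities are summable by the second Borel--Cantelli lemma.
\end{proof}

\section{Upper bounds on entropy}\label{sec:upper}

We begin with a quantitative form of Theorem \ref{main}(i).

\begin{theorem}\label{quant}
If $h_\mu>0$, then $\sum_k\exp(-C\gamma_\mu(2^k)^2/2^k)<\infty$ for every $C>1/h_\mu$. Consequently, for every probability measure $\mu$,
\begin{equation}\label{lil}
h_\mu\le\limsup_{n\to\infty}\frac{\gamma_\mu(n)^2}{n\log\log n}.
\end{equation}
\end{theorem}

\begin{proof}
Choose $0<a<a'<h_\mu$ and $C'$ with $1/a<C'<C$. Let $M$ be the sum in Lemma \ref{summable} for $a'$. Put $w_k=\gamma_\mu(2^k)^2/2^k$ and $S(\omega)=\#\{k\ge0:w_k\le\omega\}$.

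Fix $\omega\ge1$. For each $k$ with $w_k\le\omega$, set
\[
m=2^k,\qquad\gamma=\sqrt{\omega m},\qquad n=\lceil\gamma/a\rceil .
\]
If $m\ge K\omega$, then $\gamma\ge\sqrt m\ge\sqrt K$ and $m/\gamma\ge\sqrt K$. Thus for a large constant $K=K(a,a',C')\geq 1$, the condition $m\ge K\omega$ implies
\[
2\le n\le m,\qquad\gamma+\log(2m)\le a'n,\qquad\frac{\gamma+1}{\lfloor m/n\rfloor}\le C'\frac{\gamma^2}{m}=C'\omega .
\]
Lemma \ref{small} then gives $\PP(I_n\le a'n)\ge e^{-C'\omega}$. At most four values of $k$ put $n$ in a given interval $[2^j,2^{j+1})$ with $j\ge1$. Counting separately the $k$ with $2^k<K\omega$, we obtain
\[
S(\omega)\le1+\log_2(K\omega)+4Me^{C'\omega}\qquad(\omega\ge1).
\]
It follows that $\sum_ke^{-Cw_k}=C\int_0^\infty e^{-C\omega}S(\omega)\,d\omega<\infty$.

If \eqref{lil} fails, there is $b\in(0,h_\mu)$ such that $w_k\le b\log k$ for all large $k$. The series then diverges for $C=1/b>1/h_\mu$, a contradiction.
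\end{proof}

We have not determined the best constant in \eqref{lil}.

\begin{proof}[Proof of Theorem \ref{main}(i)]
The series in Theorem \ref{quant} diverges for every $C$. Hence $h_\mu=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{loglog}]
Under the first condition, $h_\mu=0$ by \eqref{lil}. Under the second, the monotonicity of $\gamma_\mu$ shows that $\gamma_\mu(2^k)^2/2^k$ is bounded along a subsequence, so $h_\mu=0$ by Theorem \ref{quant}. The last assertion is a case of Theorem \ref{main}(ii), since for $\gamma(n)=\epsilon\sqrt{n\log\log n}$, $n\ge16$, the series \eqref{series} converges when $C>\epsilon^{-2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stability}]
Let $\eta$ be such a measure on $\Gamma$. By the stability theorem of Pittet and Saloff-Coste \cite{PSC}, there are $c>0$ and an integer $L\ge1$ such that $\eta^{(2n)}(\id)\ge c\mu^{(2Ln)}(\id)$ for all $n$. The right side is at least $ce^{-L\gamma(n)}$. So Theorem \ref{main}(i) applies to $\eta$, with a constant multiple of $\gamma$.
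\end{proof}

In the rest of this section $\mu$ is finitely supported, and the constants $C_1,C_2$ depend only on $|\supp\mu|$. We first see what can be deduced from the heat kernel at one time.

\begin{lemma}\label{onescale}
Suppose that $\max\{\gamma_\mu(m),1+\log m\}\le\gamma$. Then for every integer $n\ge m/\gamma$,
\[
(\EE I_n^2)^{1/2}\le C_1n\gamma^2/m .
\]
\end{lemma}

\begin{proof}
Let $T=\lfloor m/(9\gamma)\rfloor$, and let $A$ consist of $\id$ and all $g$ such that $\mu^{(j)}(g)\ge e^{-2\gamma}$ for some $1\le j\le T$. Then $|A|\le(T+1)e^{2\gamma}\le e^{3\gamma}$. For $1\le j\le T$ we have $\lfloor m/j\rfloor\ge8\gamma$, so Lemma \ref{small} gives
\[
\PP(W_j\in A)\ge e^{-1/4}\ge\tfrac34\qquad(0\le j\le T).
\]
Let $\tau$ be the minimum of $T+1$ and the first exit time from $AA^{-1}$. We argue as in Ottaviani's inequality. If $\tau\le T$ and $W_\tau^{-1}W_T\in A$, then $W_T\notin A$. The strong Markov property yields $\frac34\PP(\tau\le T)\le\frac14$, so that $\PP(\tau=T+1)\ge\frac23$.

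Iterating the stopping time $\tau$ cuts the walk into i.i.d.\ blocks. The increment over any initial part of a block lies in $\Omega=AA^{-1}(\{\id\}\cup\supp\mu)$. Let $R$ be the number of blocks needed to reach time $n$. Then $W_n\in\Omega^R$. Time $n$ has been reached once $L=\lceil n/(T+1)\rceil\le10n\gamma/m$ blocks of length $T+1$ have occurred. Thus $R$ is at most a sum of $L$ geometric variables with success probability at least $2/3$, and $(\EE R^2)^{1/2}\le2L$. For $x\ge0$, summing over the values $r$ of $R$ gives
\[
\PP\big(I_n>R\log(2|\Omega|)+x\big)\le\sum_{r\ge1}|\Omega|^r(2|\Omega|)^{-r}e^{-x}=e^{-x}.
\]
Therefore $(\EE I_n^2)^{1/2}\le2L\log(2|\Omega|)+\sqrt2$. The lemma follows, because $\log(2|\Omega|)\le6\gamma+\log(2+2|\supp\mu|)$ and $n\gamma^2/m\ge\gamma\ge1$.
\end{proof}

Having the same estimate at $S$ dyadic times gains a factor $\log S$.

\begin{proposition}\label{manyscales}
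Let $\omega>0$ and $n\ge1$. Suppose that there are $S\ge1$ distinct powers of two $m\le\omega n^2$ with $\max\{\gamma_\mu(m),1+\log m\}\le\sqrt{\omega m}$. Then
\[
H_\mu(n)\le\frac{C_2\,n\omega}{\log(1+S)}.
\]
\end{proposition}

\begin{proof}
For bounded $S$ this follows from Lemma \ref{onescale}. For $\omega>\log(1+S)$ it follows from $H_\mu(n)\le n\log|\supp\mu|$. So assume that $S$ exceeds a large absolute constant and that $\omega\le\log(1+S)$. Put
\[
\lambda=\tfrac18\log S,\qquad L=\lceil\sqrt S\,\rceil,\qquad J=\lfloor S/L\rfloor-1 .
\]
For $1\le j\le J$, let $m_j$ be the $(jL)$-th smallest of the given powers of two. Set $\gamma_j=\sqrt{\omega m_j}$ and $T_j=m_j/\gamma_j=\gamma_j/\omega$, and let $n_j$ be the power of two in $(\lambda T_j/2,\lambda T_j]$. All the given $m$ lie in $[1/\omega,\omega n^2]$. Hence $\gamma_j\ge2^{(L-1)/2}$, $T_{j+1}\ge2^{L/2}T_j$ and $T_J\le2^{-L/2}n$. As $S$ is large,
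\[
1\le T_j\le n_j\le m_j,\qquad n_{j+1}/n_j\ge S,\qquad n_J\le n .
\]
The ratio $m_j/n_j$ is an integer and is at least $\gamma_j/\lambda$. Also $\gamma_j+\log(2m_j)\le2\gamma_j\le4\omega n_j/\lambda$. Lemmas \ref{small} and \ref{onescale} therefore give
\begin{equation}\label{two}
\PP(I_{n_j}\le4\omega n_j/\lambda)\ge e^{-2\lambda}=S^{-1/4},\qquad(\EE I_{n_j}^2)^{1/2}\le C_1\omega n_j .
\end{equation}

We now derive a recursion for $\eta_j=H_\mu(n_j)/n_j$. Fix $j<J$. Let $K=n_{j+1}/n_j$, $E=\{I_{n_{j+1}}\le4\omega n_{j+1}/\lambda\}$ and $q=\PP(E)$. The sum of i.i.d.\ variables $\Sigma=\sum_{i=1}^KI_{(i-1)n_j,\,in_j}$ is at least $I_{n_{j+1}}$. By the Cauchy--Schwarz inequality,
\[
H_\mu(n_{j+1})\le\frac{4q\omega n_{j+1}}{\lambda}+\EE[\Sigma\mathbf1_{E^c}]
\le\frac{4q\omega n_{j+1}}{\lambda}+(1-q)\EE\Sigma+\sqrt{q\operatorname{Var}\Sigma}.
\]
By \eqref{two}, $\operatorname{Var}\Sigma\le K(C_1\omega n_j)^2$ and $qK\ge S^{3/4}\ge\lambda^2$. Dividing by $n_{j+1}$, we find
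\[
\eta_{j+1}\le(1-q)\eta_j+qb,\qquad\text{where }b=(4+C_1)\omega/\lambda .
\]
Hence $(\eta_{j+1}-b)_+\le(1-S^{-1/4})(\eta_j-b)_+$. Since $\eta_1\le C_1\omega$ and $J-1\ge\sqrt S/2$,
\[
\eta_J\le b+C_1\omega\exp(-S^{1/4}/2)\le b+C_1\omega/\lambda .
\]
Finally, $H_\mu$ is non-decreasing and subadditive, so $H_\mu(n)\le\lceil n/n_J\rceil H_\mu(n_J)\le2n\eta_J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}(i)]
The bound $H_\mu(n)\le Cn$ is trivial. By \eqref{scaling} we may multiply $\gamma$ by a large constant, and so assume that $\max\{\gamma_\mu(m),1+\log m\}\le\gamma(m)$ for all $m\ge1$. Let $u>u_\gamma(n)$. Write $S(\omega)$ for the number of $k\ge0$ such that $2^k\le n\gamma(2^k)$ and $\gamma(2^k)^2\le\omega2^k$. Every such $k$ satisfies $2^k\le\omega n^2$.

If $S(\omega)\le e^{\omega/(4u)}-1$ held for all $\omega>0$, the sum in \eqref{defu} would be
\[
\int_0^\infty e^{-s}S(us)\,ds\le\int_0^\infty e^{-s}(e^{s/4}-1)\,ds=\tfrac13 ,
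\]
contrary to the choice of $u$. So for some $\omega$ we have $S(\omega)\ge1$ and $\omega/\log(1+S(\omega))<4u$. Proposition \ref{manyscales} gives $H_\mu(n)\le4C_2nu$.
\end{proof}

\section{Sharpness of the bounds}\label{sec:sharp}

In this section $C,c,c_0$ denote positive absolute constants. The values of $C$ and $c$ may change from line to line.

Let $D_0\le D_1\le\cdots$ be powers of two. Inside an algebraic closure of $\mathbb F_2$, let $\K_k$ be the field with $2^{D_k}$ elements. These fields are nested. Let $\K$ be their union, and let $V$ be the $\mathbb F_2$-vector space of finitely supported functions $\Z\to\K$. Fix a sequence $\alpha=(\alpha_y)_{y\ge1}$ with
\[
\alpha_y\in\K_k^\times\qquad\text{for }2^k\le y<2^{k+1}.
\]
Elements of $\Z\wr\Z$ are pairs $(f,z)$, where $f:\Z\to\Z$ is finitely supported and $z\in\Z$. The product is $(f,z)(f',z')=(f+f'(\cdot-z),z+z')$. The formula
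\[
\big((f,z)\cdot v\big)(x)=v(x-z)\prod_{y\ge1}\alpha_y^{f(x+y)}
\]
defines a linear action of $\Z\wr\Z$ on $V$. Write $\mathbf1_0$ for the indicator function of $0$. Let $G_\alpha$ be the subgroup of $V\rtimes(\Z\wr\Z)$ generated by
\[
t=(0,0,1),\qquad a=(0,\mathbf1_0,0),\qquad b=(\mathbf1_0,0,0).
\]
It is solvable of derived length at most $3$, and $b^2=\id$. Let $\mu$ be uniform on $\{t^{\pm1},a^{\pm1},b,\id\}$.

Each step of the walk has type $t$, $a$ or $b$, with probability $1/3$ each. A step of type $b$ at time $j$ equals $b^{\epsilon_j}$, where $\epsilon_j\in\{0,1\}$ is a fair bit. Write $W_n=(\Phi_n,F_n,Z_n)$. The law of the base walk $(F_n,Z_n)$ does not depend on $\alpha$, and
\begin{equation}\label{lamps}
\Phi_n=\sum_{j\le n\text{ of type }b}\epsilon_jv_j,\qquad v_j=(F_j,Z_j)\cdot\mathbf1_0 .
\end{equation}
The function $v_j$ is supported at the single point $Z_j$, where it takes the value
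\[
\chi_j=\prod_{y\ge1}\alpha_y^{F_j(Z_j+y)}.
\]

\begin{lemma}\label{return}
For every $\alpha$ and all $k\ge0$, $m\ge1$,
\[
-\log\mu^{(2m)}(\id)\le2m4^{-k}+2^{k+1}\big(D_k+\log(2m+1)+1\big).
\]
\end{lemma}

\begin{proof}
For the walk $Z$ killed at $\pm2^k$, the function $\cos(\pi z/2^{k+1})$ is an eigenfunction with eigenvalue $\frac23+\frac13\cos(\pi/2^{k+1})\ge\exp(-4^{-k})$. Its maximum is at $0$. So the event that $|Z_j|<2^k$ for all $j\le m$ has probability at least $\exp(-m4^{-k})$.

On this event, $F_j$ and $\Phi_j$ are supported in $(-2^k,2^k)$ for all $j\le m$. Thus $\chi_j$ involves only those $\alpha_y$ with $y<2^{k+1}$, and $\Phi_m$ takes values in $\K_k$. Since also $|F_m|\le m$, the point $W_m$ lies in a fixed set $A$ with
\[
|A|\le2^{k+1}\big((2m+1)2^{D_k}\big)^{2^{k+1}}.
\]
By symmetry and the Cauchy--Schwarz inequality, $\mu^{(2m)}(\id)\ge\mu^{(m)}(A)^2/|A|$.
\end{proof}

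For $k\ge-1$, consider the random set of times
\[
\CC_k=\{j\ge0:\ Z_j=0\text{ and }F_j(y)=0\text{ for all }y\ge2^{k+1}\}.
\]
These sets increase with $k$, and their union is $\{j:Z_j=0\}$.

\begin{lemma}\label{visits}
For $k\ge-1$ and $s\ge1$,
\[
\EE|\CC_k|\le C2^k,\qquad\PP\big(\CC_k\not\subset[0,s]\big)\le C2^{3k/2}s^{-1/6}.
\]
\end{lemma}

\begin{proof}
Let $y=2^{k+1}$, and let $0=\sigma_0<\sigma_1<\cdots$ be all the times at which $Z_j=0$. The process
\[
Y_i=\big(F_{\sigma_i}(y),F_{\sigma_i}(y+1),F_{\sigma_i}(y+2)\big)
\]
is a random walk on $\Z^3$, and $\sigma_i\in\CC_k$ implies $Y_i=0$. For $l=0,1,2$, let $L_l$ be the number of steps of type $a$ made at the site $y+l$ before time $\sigma_1$. The walk $Z$ reaches $y$ before $\sigma_1$ with probability $1/(6y)$. By prescribing the next five steps, we see that $\PP(L_0,L_1,L_2\ge1)\ge c/y$. Averaging over the signs of the steps of type $a$ gives, for $\theta=(\theta_0,\theta_1,\theta_2)$,
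\[
\big|\EE e^{\sqrt{-1}\,\theta\cdot Y_1}\big|\le\EE\prod_l|\cos\theta_l|^{L_l}\le1-\frac cy\Big(1-\prod_l|\cos\theta_l|\Big).
\]
The right side is $\pi$-periodic in each variable, and is at most $\exp(-c|\theta|^2/y)$ on $[-\pi/2,\pi/2]^3$. By Fourier inversion, $\PP(Y_i=0)\le C\min\{1,(y/i)^{3/2}\}$. Summing over $i$ proves the first bound.

The classical estimate $\PP(\sigma_1>s)\le Cs^{-1/2}$ gives $\PP(\sigma_r>s)\le r\EE[\min\{\sigma_1,s\}]/s\le Crs^{-1/2}$. Therefore
\[
\PP\big(\CC_k\not\subset[0,s]\big)\le\PP(\sigma_r>s)+\sum_{i>r}\PP(Y_i=0)\le Crs^{-1/2}+Cy^{3/2}r^{-1/2}.
\]
Take $r=\lceil s^{1/3}\rceil$.
\end{proof}

The next proposition is the main step. The number of times in $\CC_k$ has an exponential tail on the scale $2^k$. We choose $\alpha$ so that, with good probability, the corresponding increments satisfy no linear relation with $\mathbf 1_0$ as long as their number is at most $D_k/3$.

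\begin{proposition}\label{rank}
There are absolute constants $B,c>0$ with the following property. If $D_k\ge B(k+1)$ for all $k\ge0$, then $\alpha$ can be chosen so that $H_\mu(n)\ge cun$ for all $n\ge1$ and $u\in(0,1]$ satisfying
\begin{equation}\label{cond}
\sum_{k\ge0:\ 4^k\le n}\exp\left(-\frac{D_k}{u2^k}\right)\le\frac34 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: marking.} Let $\delta\in\{\frac14,\frac18,\dots\}$. Mark each step of type $b$ with probability $3\delta$, independently of everything else, so that each time $j\ge1$ is marked with probability $\delta$. Let $M$ be the set of marked times, and write $\PP_\delta,\EE_\delta$ for the resulting law and expectation.

Put $N_k=|M\cap\CC_k|$. A step of type $b$ does not move the base walk, so by Lemma \ref{visits},
\begin{equation}\label{mean}
\EE_\delta N_k=\delta\,\EE|\CC_k|\le C\delta2^k .
\end{equation}
The set $\CC_k$ consists of the times at which the Markov chain $(Z_j,F_j|_{[2^{k+1},\infty)})$ is at its starting point. By the strong Markov property $N_k$ is geometric, that is, $\PP_\delta(N_k\ge r)=(1+1/\EE_\delta N_k)^{-r}$ for integers $r\ge0$. Since $1+x\ge2^{\min\{1,x\}}$ for $x\ge0$, we have for $k\ge0$
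\begin{equation}\label{tail}
\PP_\delta(N_k>D_k/3)\le2^{-D_k/3}+\exp\left(-\frac{cD_k}{\delta2^k}\right).
\end{equation}

\emph{Step 2: the choice of $\alpha$.} For a finite set of times $I$ and $k\ge-1$, put
\[
q_k(I)=1+\sum_{j\in I\cap\CC_k}\chi_j\in\K .
\]
For $k\ge0$ let $s_k=2^{D_k/3}$. Let $M_k$ consist of the first $\lfloor D_k/3\rfloor$ elements of $M\cap\CC_k\cap[1,s_k]$, or of all of them if there are fewer. Define the event
\[
\mathcal B_k=\{\text{some }I\subset M_k\text{ has }q_{k-1}(I)\ne0\text{ and }q_k(I)=0\}.
\]
This event requires $M_k\ne\emptyset$, and it does not involve $n$.

Choose the $\alpha_y$ independently and uniformly in their respective groups $\K_k^\times$. Condition on the base walk, on the marks, and on all $\alpha_y$ with $y<2^k$. Fix $I\subset M_k$ with $q_{k-1}(I)\ne0$. Then $q_k(I)$ is a Laurent polynomial over $\K_k$ in the $2^k$ variables $\alpha_y$, $2^k\le y<2^{k+1}$. Its constant term is $q_{k-1}(I)$, so it is not the zero polynomial. For $j\in I$ we have $\sum_y|F_j(y)|\le j\le s_k$. Multiplying by the product of the variables, raised to the power $\lfloor s_k\rfloor$, thus gives a polynomial of total degree at most $(2^k+1)s_k$.

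By the Schwartz--Zippel lemma \cite{Sch}, a non-zero polynomial of total degree $d$ vanishes with probability at most $d/|\Omega|$ when its variables are independent and uniform in a finite subset $\Omega$ of the field. There are at most $2^{D_k/3}$ choices of $I$. Using \eqref{mean}, the average of $\PP_\delta(\mathcal B_k)$ over $\alpha$ is at most
\[
\PP_\delta(N_k\ge1)\cdot2^{D_k/3}\cdot\frac{(2^k+1)s_k}{2^{D_k}-1}\le C\delta4^k2^{-D_k/3}.
\]
If $B$ is large, the sum of these bounds over all $k\ge0$ and all $\delta\in\{\frac14,\frac18,\dots\}$ is at most $1/10$. We may therefore fix one sequence $\alpha$ such that
\begin{equation}\label{choice}
\sum_{k\ge0}\PP_\delta(\mathcal B_k)\le\frac1{10}\qquad\text{for every }\delta\in\{\tfrac14,\tfrac18,\dots\}.
\end{equation}

\emph{Step 3: linear independence.} Let $n,u$ satisfy \eqref{cond}, and let $\ell$ be the largest integer with $4^\ell\le n$. Take for $\delta$ the power of $1/2$ in $(c_0u/2,c_0u]$, where $c_0\le1/4$ is a small absolute constant. Consider the following events.
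\begin{enumerate}
\item[(a)] None of the events $\mathcal B_k$ occurs.
\item[(b)] $\CC_k\subset[0,s_k]$ for all $k\ge0$.
\item[(c)] $N_{-1}=0$.
\item[(d)] $N_k\le D_k/3$ for $0\le k\le\ell$.
\item[(e)] At most $D_\ell/3$ marked times $j\le n$ have $Z_j=0$.
\end{enumerate}
If $B$ is large and $c_0$ is small, each of them fails with probability at most $1/10$. For (a) this is \eqref{choice}. For (b), Lemma \ref{visits} gives the bound $C\sum_k2^{3k/2-D_k/18}$. For (c), use \eqref{mean}. For (d), take $c_0\le c/11$ with $c$ as in \eqref{tail}; then \eqref{tail} and \eqref{cond} give the bound $\sum_k2^{-D_k/3}+(3/4)^{11}$, where $(3/4)^{11}<1/20$. For (e), the expected number of such times is at most $C\delta\sqrt n\le2Cc_0u2^\ell$, while \eqref{cond} implies $D_\ell\ge u2^\ell\log(4/3)$; now apply Markov's inequality.

We claim that on the intersection of these five events, $\mathbf1_0$ is not in the $\mathbb F_2$-span of the $v_j$ with $j\in M\cap[1,n]$. Suppose that it is. Evaluating at $0$, we find $I\subset M\cap[1,n]$ with $Z_j=0$ for all $j\in I$ and $1+\sum_{j\in I}\chi_j=0$. Then $q_k(I)=0$ for large $k$, whereas $q_{-1}(I)=1$ by (c). So there is $k\ge0$ with $q_{k-1}(I)\ne0$ and $q_k(I)=0$.

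The set $M\cap\CC_k\cap[1,n]$ has at most $D_k/3$ elements: by (d) if $k\le\ell$, and by (e) and $D_\ell\le D_k$ if $k>\ell$. It is an initial segment of $M\cap\CC_k$, so by (b) it is contained in $M_k$. Hence $I\cap\CC_k$ witnesses $\mathcal B_k$, which contradicts (a). This proves the claim, and so
\begin{equation}\label{indep}
\PP_\delta\big(\mathbf1_0\notin\operatorname{span}\{v_j:j\in M\cap[1,n]\}\big)\ge\tfrac12 .
\end{equation}

\emph{Step 4: entropy.} The dimension of the span in \eqref{indep} is the number of $j\in M\cap[1,n]$ such that $v_j$ is not in the span of the $v_i$ with $i\in M\cap(j,n]$. Apply the invertible linear map $(F_j,Z_j)^{-1}$ to these vectors. By the Markov property and \eqref{indep}, each $j\le n$ is counted with probability at least $\delta/2$. So the expected dimension is at least $\delta n/2$.

Now condition on the base walk, the types and the marks. By \eqref{lamps}, $\Phi_n$ is then uniform on a finite vector space which contains this span. Conditioning does not increase entropy, so $H_\mu(n)\ge\frac12\delta n\log2\ge cun$.
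\end{proof}

It remains to choose the dimensions $D_k$ in terms of $\gamma$.

\begin{proof}[Proof of Theorem \ref{entropy}(ii)]
It is enough to obtain the conclusion with $\mu^{(2n)}(\id)\ge e^{-32\gamma(n)}$. Indeed, we can then apply it to $\gamma/32$, and $u_{\gamma/32}\ge32^{-2}u_\gamma$ by \eqref{scaling}.

For $i\ge0$ put
\[
\gamma_i=\gamma(2^i),\qquad T_i=2^i/\gamma_i,\qquad w_i=\gamma_i^2/2^i,\qquad
g_i=\gamma_i/\sqrt{T_i}=w_i\sqrt{T_i}.
\]
The sequence $g_i=(\gamma_i/2^{i/3})^{3/2}$ is non-decreasing. Moreover $T_i\to\infty$ and $T_{i+1}\le2T_i$. Let $i(k)$ be the least $i$ with $T_i\ge4^k/2$. There is $k_0$ such that $i(k)\ge1$ for $k\ge k_0$, and then
\begin{equation}\label{Tk}
4^k/2\le T_{i(k)}<4^k\qquad(k\ge k_0).
\end{equation}
In particular, $k\mapsto i(k)$ is injective on $k\ge k_0$. Let $D_k$ be the least power of two which is at least $\max\{B(k+1),2g_{i(k)}\}$. This sequence is non-decreasing. Take $\alpha$ from Proposition \ref{rank}.

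We first bound the entropy. Choose $u_0\in(0,1]$ with $\sum_{k<k_0}\exp(-D_k/(u_02^k))\le1/4$, and set $u=\frac12\min\{u_0,u_\gamma(n)\}$. If $k\ge k_0$ and $4^k\le n$, then \eqref{Tk} gives $D_k/2^k\ge w_{i(k)}$ and $2^{i(k)}\le n\gamma_{i(k)}$. So the terms of \eqref{cond} with $k\ge k_0$ are bounded by distinct terms of the sum in \eqref{defu}. That sum is less than $1/2$, since $u<u_\gamma(n)$. Thus \eqref{cond} holds, and $H_\mu(n)\ge\frac12cu_0\,n\min\{1,u_\gamma(n)\}$.

We next bound the return probability. For large $i$, let $k\ge k_0$ be the largest integer with $i(k)\le i$. Since $i<i(k+1)$, we have $T_i<2\cdot4^k$, that is, $2^i4^{-k}<2\gamma_i$. By \eqref{Tk}, $2^kg_{i(k)}\le\sqrt2\,\gamma_i$. Also $4^k\le2T_{i(k)}\le2^{1+(1-\beta)i}/\gamma(1)$. As $(1-\beta)/2<\beta$, it follows that $2^k(k+i)=o(\gamma_i)$. We apply Lemma \ref{return} with $m=2^i$ and $D_k\le2B(k+1)+4g_{i(k)}$, and obtain for large $i$
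\[
-\log\mu^{(2^{i+1})}(\id)\le\big(4+8\sqrt2+o(1)\big)\gamma_i\le16\gamma_i .
\]
For $2^i\le n<2^{i+1}$ we conclude that
\[
\mu^{(2n)}(\id)\ge\mu^{(2^{i+2})}(\id)\ge\mu^{(2^{i+1})}(\id)^2\ge e^{-32\gamma(n)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
We replace $\gamma$ by a regular minorant. Let $w_j=\gamma(2^j)^2/2^j$, and fix $C_0$ with $\sum_je^{-C_0w_j}<\infty$. Then $w_*=\inf_jw_j>0$. Define
\[
\tilde\gamma(x)=\inf_{j\ge0}\ \gamma(2^j)\max\big\{(x/2^j)^{2/5},(x/2^j)^{3/5}\big\},\qquad x\ge1 .
\]
The function $\tilde\gamma(x)/x^{2/5}$ is non-decreasing, and $\sqrt{w_*x}\le\tilde\gamma(x)\le\gamma(1)x^{3/5}$. Taking $j$ with $2^j\le x<2^{j+1}$ shows that $\tilde\gamma\le2\gamma$. Furthermore $\tilde\gamma(2^k)^2/2^k=\inf_j2^{|k-j|/5}w_j$, and hence
\[
\sum_k\exp\left(-C_0\frac{\tilde\gamma(2^k)^2}{2^k}\right)\le\sum_je^{-C_0w_j}\sum_{l\in\Z}\exp\big(-C_0(2^{|l|/5}-1)w_*\big)<\infty .
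\]
By dominated convergence, the series \eqref{series} for $\tilde\gamma/2$ is less than $1/2$ when $C$ is large. This means that $\inf_nu_{\tilde\gamma/2}(n)>0$. Theorem \ref{entropy}(ii), applied to $\tilde\gamma/2\le\gamma$, provides a walk with $\mu^{(2n)}(\id)\ge e^{-\gamma(n)}$ for large $n$ whose entropy grows linearly. By the entropy criterion, it does not have the Liouville property.
\end{proof}

\begin{thebibliography}{SCZ18}

\bibitem[Ave76]{Avez}
A.~Avez. Harmonic functions on groups. In \emph{Differential geometry and relativity}, pages 27--32. Reidel, Dordrecht, 1976.

\bibitem[BZ21]{BZ}
J.~Brieussel and T.~Zheng. Speed of random walks, isoperimetry and compression of finitely generated groups. \emph{Ann. of Math. (2)}, 193(1):1--105, 2021.

\bibitem[Der80]{Der}
Y.~Derriennic. Quelques applications du th\'eor\`eme ergodique sous-additif. \emph{Ast\'erisque}, 74:183--201, 1980.

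\bibitem[EF22]{EF}
A.~Erschler and J.~Frisch. Poisson boundary of group extensions (also titled Poisson boundary of nilpotent-by-abelian groups). arXiv:2206.11111, 2022.

\bibitem[Ers03]{Ers}
A.~Erschler. On drift and entropy growth for random walks on groups. \emph{Ann. Probab.}, 31(3):1193--1204, 2003.

\bibitem[Gou16]{Gou}
A.~Gournay. The Liouville property and Hilbertian compression. \emph{Ann. Inst. Fourier (Grenoble)}, 66(6):2435--2454, 2016.

\bibitem[Kai00]{Kai}
V.~A. Kaimanovich. The Poisson formula for groups with hyperbolic properties. \emph{Ann. of Math. (2)}, 152(3):659--692, 2000.

\bibitem[KV83]{KV}
V.~A. Kaimanovich and A.~M. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.}, 11(3):457--490, 1983.

\bibitem[KV15]{KoV}
M.~Kotowski and B.~Vir\'ag. Non-Liouville groups with return probability exponent at most $1/2$. \emph{Electron. Commun. Probab.}, 20:no.~12, 2015.

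\bibitem[MB14]{MB}
N.~Matte Bon. Subshifts with slow complexity and simple groups with the Liouville property. \emph{Geom. Funct. Anal.}, 24(5):1637--1659, 2014. arXiv:1402.2234.

\bibitem[PSC00]{PSC}
Ch.~Pittet and L.~Saloff-Coste. On the stability of the behavior of random walks on groups. \emph{J. Geom. Anal.}, 10(4):713--737, 2000.

\bibitem[PZ20]{PZ}
Y.~Peres and T.~Zheng. On groups, slow heat kernel decay yields Liouville property and sharp entropy bounds. \emph{Int. Math. Res. Not. IMRN}, 2020(3):722--750, 2020. arXiv:1609.05174.

\bibitem[Sch80]{Sch}
J.~T. Schwartz. Fast probabilistic algorithms for verification of polynomial identities. \emph{J. ACM}, 27(4):701--717, 1980.

\bibitem[SCZ16]{SZ}
L.~Saloff-Coste and T.~Zheng. Random walks and isoperimetric profiles under moment conditions. \emph{Ann. Probab.}, 44(6):4133--4183, 2016.

\bibitem[SCZ18]{SZperm}
L.~Saloff-Coste and T.~Zheng. Isoperimetric profiles and random walks on some permutation wreath products. \emph{Rev. Mat. Iberoam.}, 34(2):481--540, 2018. arXiv:1510.08830.

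\end{thebibliography}

\end{document}
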